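\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\pr}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\Th}{\Theta}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\title{The Sharp H\"older Threshold for Active Scalar Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

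\begin{document}
\maketitle

\begin{abstract}
We study the equation $\pr_t\theta+\nab\cdot(u\theta)=0$ on $\T^d$, where the incompressible drift $u$ is obtained from $\theta$ by a smooth Fourier multiplier of order zero. If the multiplier is not odd, we prove that nontrivial $C^\alpha_{t,x}$ solutions with compact support in time exist if and only if $\alpha<1/3$. The solutions we construct have modulus of continuity $r^{1/3}\exp(B\sqrt{\log(1/r)})$, and they satisfy an $h$-principle when the even part of the symbol spans $\R^d$. At the endpoint, we show that all solutions in $L^3_tC^{1/3}_x$ conserve energy, as do all solutions with modulus $o((r\log\log(1/r))^{1/3})$. The conservation theorem extends to passive scalars on the critical Obukhov--Corrsin line.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper identifies the H\"older exponents for which the inviscid \emph{active scalar equation}
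\begin{equation}\label{eq:AS}
\pr_t\theta+\dv(\theta u)=0,\qquad u=T[\theta],\qquad \hat u(\xi)=m(\xi)\hat\theta(\xi)
\end{equation}
has weak solutions that fail to conserve the energy $\int\theta^2dx$. We work on $\T^d=(\R/2\pi\Z)^d$, $d\ge2$, and weak solutions are understood in the sense of distributions. Throughout, the symbol $m$ is smooth and homogeneous of degree $0$ on $\R^d\setminus\{0\}$, with
\[ m(-\xi)=\overline{m(\xi)},\qquad \xi\cdot m(\xi)=0,\qquad m(0)=0 .\]
Thus $u$ is real and divergence free. We write
\[ A(\xi)=m(\xi)+m(-\xi)\in\R^d \]
and call $m$ \emph{nondegenerate} if the values of $A$ span $\R^d$. For $d=2$ this is the same as saying that $m$ is not odd, because $A(\xi)\perp\xi$ and the set $\{A\ne0\}$ is open. Two examples should be kept in mind.
\begin{enumerate}
\item The \emph{incompressible porous media} equation has the even symbol $m(\xi)=|\xi|^{-2}\xi_d\,\xi-\mathbf e_d$, which is nondegenerate in every dimension.
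\item The \emph{surface quasi-geostrophic} (SQG) equation has the odd symbol $m(\xi)=i|\xi|^{-1}\xi^\perp$.
\end{enumerate}

For even symbols, bounded solutions that do not conserve energy were found in \cite{CFG,Sh,Sz}. Continuous ones were first constructed by Isett and Vicol \cite{IV}, who adapted the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}. For nondegenerate $m$ they obtained compactly supported solutions and an $h$-principle in $C^\alpha_{t,x}$ for $\alpha<1/(1+4d)$, that is, $\alpha<1/9$ in the plane. Onsager's conjecture for the Euler equations has since been proved in three dimensions by Isett \cite{I1} (see also \cite{BDSV}) and in two dimensions by Giri and Radu \cite{GR}. The Newton--Nash iteration of \cite{GR} was applied to odd symbols, where the relevant invariant is the Hamiltonian, in \cite{DGR,IL,Z}. The work closest to ours is that of Zhao \cite[Appendix D]{Z}, who states the existence of nontrivial compactly supported $C^\alpha$ solutions, $\alpha<1/3$, for even symbols in dimensions two and three, and outlines a proof without details.

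In the other direction, the commutator estimates of \cite{CET,CCFS} give conservation of energy for $\alpha>1/3$ and in the class $L^3_tB^{1/3}_{3,c(\mathbb N)}$; see \cite{AW} for active scalars. The latter class does not contain $C^{1/3}$, where these estimates only show that the energy flux is bounded. To our knowledge the case $\alpha=1/3$ has been undecided, as it still is for the Euler equations \cite{I2}.

Our first theorem gives the whole range, including the endpoint.

\begin{thm}[The Sharp H\"older Range]\label{thm:main}
Let $d\ge2$ and suppose that $m$ is not odd. Let $I$ be a nonempty bounded open interval and let $0<\alpha<1$. Then \eqref{eq:AS} has a nonzero weak solution with $\theta,u\in C^\alpha_{t,x}(\R\times\T^d)$ and with compact support in $I\times\T^d$ if and only if $\alpha<1/3$.
\end{thm}

The existence statement comes from an $h$-principle in a class that is contained in $C^\alpha$ for every $\alpha<1/3$. For $0<r\le1$ put
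\[ \omega_B(r)=r^{1/3}\exp\big(B\sqrt{\log(1/r)}\big). \]

\begin{thm}[$h$-principle]\label{thm:h}
Suppose that $m$ is nondegenerate. There is a constant $B=B(m)$ with the following property. Let $f$ be the sum of a constant and a function in $C_c^\infty(\R\times\T^d)$ whose spatial mean vanishes at all times. Let $J\subset\R$ be an open set containing the time support of $\pr_tf+\dv(fT[f])$. Then there are weak solutions $(\theta_n,u_n)$ of \eqref{eq:AS} on $\R\times\T^d$ such that
\begin{enumerate}
\item $\theta_n=f$ for $t\notin J$, and $\theta_n\rightharpoonup f$ weak-$*$ in $L^\infty$;
\item $|\theta_n(z)-\theta_n(z')|+|u_n(z)-u_n(z')|\le C_n\,\omega_B(|z-z'|)$ for all space-time points with $0<|z-z'|\le1$.
\end{enumerate}
\end{thm}

Nondegeneracy cannot be dropped from Theorem~\ref{thm:h}, by \cite[Theorem 1.6]{IV}. For comparison, the modulus obtained for the Euler equations in \cite{I2} has $\log(1/r)\log\log(1/r)$ under the square root. The following consequence raises the regularity in \cite[Theorem 1.2]{IV} to the same level.

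\begin{cor}\label{cor:glue}
Let $m$ be nondegenerate and let $\theta_{(0)}$ be a smooth solution on $(-t_0,t_0)\times\T^d$. There is a global weak solution with modulus $C\omega_B$ that equals $\theta_{(0)}$ for $|t|\le t_0/2$ and is constant for $|t|\ge4t_0/5$.
\end{cor}

The other half of Theorem~\ref{thm:main} is a conservation law that holds at the critical exponent and slightly beyond it. Denote the spatial modulus of continuity of a function $f$ by
\[ \omega_f(r)=\sup_t\sup_{|x-y|\le r}|f(t,x)-f(t,y)| .\]

\begin{thm}[Conservation of Energy at the Endpoint]\label{thm:end}
Let $m$ be any symbol as above, odd or not, and let $\theta$ be a weak solution of \eqref{eq:AS} on $I\times\T^d$, with $I$ a bounded open interval. Assume that either
\begin{enumerate}
\item[(a)] $\theta\in L^3(I;C^{1/3}(\T^d))$, or
\item[(b)] $\theta$ is bounded and $\omega_\theta(r)=o\big((r\log\log(1/r))^{1/3}\big)$ as $r\to0$.
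\end{enumerate}
Then $\pr_t\theta^2+\dv(\theta^2u)=0$ in the sense of distributions. In particular the energy is constant.
\end{thm}

The relation between $u$ and $\theta$ plays almost no role here. For $\ell>0$ define the truncated seminorm
\[ [f]_{\gamma,\ell}=\sup_{x,y}\frac{|f(x)-f(y)|}{\max(|x-y|,\ell)^\gamma}. \]

\begin{thm}[Passive Scalars at Critical Regularity]\label{thm:passive}
Let $\alpha,\beta>0$ satisfy $2\alpha+\beta=1$. Suppose that $\pr_t\theta+\dv(\theta u)=0$ and $\dv u=0$ on $I\times\T^d$, with $I$ a bounded open interval. Assume that either
\begin{enumerate}
\item[(a)] $\theta\in L^p_tC^\alpha_x$ and $u\in L^q_tC^\beta_x$ with $2/p+1/q\le1$, or
\item[(b)] $\theta$ and $u$ are bounded, and
\[ \big(1+\sup_t\,[\theta]_{\alpha,\ell}\big)^2\big(1+\sup_t\,[u]_{\beta,\ell}\big)=o(\log\log(1/\ell))\qquad\text{as }\ell\to0 .\]
\end{enumerate}
Then $\pr_t\theta^2+\dv(\theta^2u)=0$ in the sense of distributions.
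\end{thm}

The line $2\alpha+\beta=1$ is the Obukhov--Corrsin threshold. Conservation above it is well known (see \cite{DEIJ,CCS}), and examples of anomalous dissipation below it are given in \cite{CCS,BSW}.

\subsection{Difficulties and new ideas}

There are divergence free fields of critical regularity whose energy flux does not vanish at small scales \cite{Ey,CCFS}. One therefore does not expect an estimate at a fixed time to prove Theorem~\ref{thm:end}, and our proof uses the evolution. The following heuristic, which is not used in the proof, explains the result. For a $C^{1/3}$ solution there is a single bounded function $D$ such that
\[ \pr_tF(\theta)+\dv(F(\theta)u)=-F''(\theta)D\qquad\text{for all smooth }F. \]
If $D$ has a sign, this says formally that $\theta$ is a martingale along suitable random trajectories, with quadratic variation $2\int|D|dt$. But $\theta$ is $C^{1/2}$ in time along trajectories (compare \cite{I3}), and the law of the iterated logarithm forbids this for a nonconstant martingale.

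The actual proof is Eulerian and needs no sign condition. Taking $F(\theta)=e^{k\theta}$, we show that the flux is small when it is averaged against a weight that favors the largest nearby values of $\theta$. There is one such weight for every length scale. After their common mean is subtracted, the weights are almost orthogonal. Averaging over many scales then shows that the flux itself is small.

For the construction, we take from \cite{IV} the scalar-stress equation, the Microlocal Lemma, the cancellation in the self-interaction of a wave, and the use of a constant vector to make the squared amplitudes positive. From Giri and Radu \cite{GR} we take the idea of using the linearized equation to place waves with different directions on disjoint time intervals, and of transporting the phases by the corrected velocity. Temporal correctors of this kind go back to \cite{CL}, and evolving an antidivergence of the correction is familiar from gluing \cite{I1,BDSV}.

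Our change is to treat the linearized equation as an \emph{exact control problem}, with the wave amplitudes as controls, and to solve it by a Neumann series. This takes the place of the repeated Newton steps of \cite{GR}; a different way to avoid those steps appears in \cite{GS}. No gluing error arises, and no bounds on advective derivatives are propagated. A paraproduct and a final frequency cutoff ensure that each stage loses only a constant factor, which yields the modulus $\omega_B$. The aim of avoiding losses of powers of the frequency is that of \cite{I2}.

\subsection{Outline of the Paper}

Section~\ref{sec:outline} describes one stage of the iteration. The Main Lemma is stated in Section~\ref{sec:mainLem} and proved in Sections~\ref{sec:micro}--\ref{sec:stress}. Section~\ref{sec:iterate} deduces the existence results. Section~\ref{sec:rigid}, which is independent of the construction, proves the conservation results. Open questions are collected in Section~\ref{sec:concl}.

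\subsection{Notation}

Functions on a torus are regarded as periodic functions on $\R^d$. We write $\|f\|_s$ for the $C^s$ norm in $x$ and, for $s\notin\Z$, $[f]_s$ for the top order seminorm. Except in Section~\ref{sec:rigid}, a supremum over time is understood. Repeated tensor indices $k,l$ are summed.

Fix a smooth radial function $\chi$ that equals $1$ on $|\zeta|\le1$ and vanishes on $|\zeta|\ge2$. The operator $P_{\le\mu}$ has symbol $\chi(\zeta/\mu)$, and $P_{>\mu}=1-P_{\le\mu}$, $P_\mu=P_{\le\mu}-P_{\le\mu/2}$. Sums over $\mu$ are dyadic. The letter $M$ denotes a multiplier of order zero, meaning one whose symbol is smooth and $0$-homogeneous away from the origin. We use Bernstein's inequalities and the standard facts \cite[Chapter 2]{BCD}
\[ [f]_s\approx\sup_\mu\mu^s\|P_\mu f\|_0\quad(0<s\notin\Z),\qquad \|MP_\mu f\|_0\les\|P_\mu f\|_0\les\|f\|_0 . \]
Summation in $\mu$ gives, for $0<s\notin\Z$,
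\begin{equation}\label{eq:LP}
\begin{gathered}
{}[Mf]_s\les[f]_s,\qquad \|MP_{>1}f\|_s\les\|f\|_s,\\
\|M\nab P_{\le1}f\|_0\les\|f\|_0,\qquad \|M\nab f\|_s\les\|f\|_{s+1}.
\end{gathered}
\end{equation}
None of these constants depends on the period. On $\T^d$ we also have
\begin{equation}\label{eq:mod}
\|P_\mu f\|_0\les\omega_f(1/\mu),\qquad \omega_{Mf}(r)\les\sum_{\mu\ge1}\min(1,\mu r)\,\omega_f(1/\mu).
\end{equation}

\section{Basic Technical Outline}\label{sec:outline}

A \textbf{scalar-stress field} is a pair $(\theta,R)$ of bounded continuous functions, $R$ vector valued, that satisfies
\begin{equation}\label{eq:SS}
\pr_t\theta+\dv(\theta u)=\dv R,\qquad u=T[\theta]
\end{equation}
in the sense of distributions. Choose units in which $\theta$ and $R$ have frequency $1$, $\nab\theta$ is small, and $R$ has size $\si^2\ll1$. We add to $\theta$ a slowly varying function $\psi$ of size $\si^2$ and a wave $w$ of amplitude $\si$ and frequency $\la$. With $\tilde u=u+T[\psi]$, the left side of \eqref{eq:SS} becomes
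\begin{equation}\label{eq:expand}
\begin{split}
&\dv R+\big(\pr_t\psi+u\cdot\nab\psi+T[\psi]\cdot\nab\theta\big)+\dv(wT[w])\\
&\qquad+\dv(\psi T[\psi])+(\pr_t+\tilde u\cdot\nab)w+T[w]\cdot\nab(\theta+\psi).
\end{split}
\end{equation}

A wave $w=2a\cos(\la\xi)$ contributes the low frequency term $a^2A(\nab\xi)$ to $wT[w]$, so it can cancel only one component of a stress. We divide each unit time interval into $d$ parts and use a different direction on each. The correction $\psi$ stores every component of $R$ until the corresponding wave is present. It is chosen so that the low frequency part of the first line of \eqref{eq:expand} cancels, and so that $\psi=0$ at both ends of the interval.

The terms on the second line produce stresses of size $\si^4$, $\si/\la$ and $\si/\la$. We therefore take $\la=\si^{-3}$. The square root of the stress then shrinks by the factor $\si$ while the frequency grows by the factor $\si^{-3}$, which accounts for the exponent $1/3$.

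\section{The Main Lemma}\label{sec:mainLem}

In Sections~\ref{sec:mainLem}--\ref{sec:stress} the symbol $m$ is nondegenerate and implicit constants depend only on $m$. By continuity and homogeneity, we can fix nonzero $\xi^{(1)},\dots,\xi^{(d)}\in\Z^d$ such that the vectors $\hat A_j=A(\xi^{(j)})$ form a basis of $\R^d$.

\begin{defn}
A scalar-stress field on $\R\times\T^d$ has \textbf{frequency and energy levels below} $(\Xi,e_v,e_R)$ if
\[ [\theta]_s\le\Xi^se_v^{1/2}\quad\text{for }s\in\{\tfrac12,\tfrac92\},\qquad \|R\|_0\le e_R,\qquad [R]_{7/2}\le\Xi^{7/2}e_R .\]
\end{defn}

\begin{lem}[The Main Lemma]\label{lem:main}
There is an integer $C_0\ge2$, depending only on $m$, with the following property. Let $(\theta,R)$ have levels below $(\Xi,e_v,e_R)$, where $\Xi$ is a positive integer and $e_v\ge e_R>0$. Let $N$ be an integer with
\[ N\ge C_0(e_v/e_R)^{1/2}. \]
Then there is a scalar-stress field $(\theta+\Th,R_1)$ with levels below
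\[ (N^3\Xi,\ C_0e_R,\ C_0N^{-2}e_R). \]
The correction has the form $\Th=\dv W$, and
\begin{equation}\label{eq:corr}
\|\Th\|_0+\frac{\|\nab\Th\|_0}{N^3\Xi}+N\Xi\,\|W\|_0\le C_0e_R^{1/2}.
\end{equation}
Both $\Th$ and $R_1$ vanish at all times whose distance from the time support of $R$ exceeds $\tau=(N\Xi e_R^{1/2})^{-1}$.
\end{lem}

\section{The Microlocal Lemma}\label{sec:micro}

Let $\Lambda=1+\max_j|\xi^{(j)}|$. For $\la\ge8$ put $Q=P_{\le\Lambda\la}-P_{\le\la/4}$. The symbol of $Q$ equals $1$ on $\la/2\le|\zeta|\le\Lambda\la$ and is supported in $\la/4\le|\zeta|\le2\Lambda\la$. The first estimate below is a form of \cite[Lemma 4.1]{IV}.

\begin{lem}[Microlocal Lemma]\label{lem:micro}
Let $h=be^{i\la\xi}$ be periodic, where $\xi$ is real, $1/2\le|\nab\xi|\le\Lambda$ and $|\nab^2\xi|\le1$. For every multiplier $M$ of order zero,
\begin{align}
\|MQh-M(\nab\xi)h\|_0&\les_M\la^{-1}\|b\|_1,\label{eq:micro1}\\
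\|MP_{>1}h-M(\nab\xi)h\|_0&\les_M\la^{-2/3}\|b\|_1 .\label{eq:micro2}
\end{align}
\end{lem}

\begin{proof}
The kernel of $MQ$ is $\la^dK(\la z)$, where $K$ is a fixed Schwartz function with $\hat K(\nab\xi)=M(\nab\xi)$. Taylor's formula gives
\[ h(x-z)=h(x)e^{-i\la\nab\xi(x)\cdot z}+O\big(\|b\|_1(|z|+\la|z|^2)\big). \]
Integrating against the kernel proves \eqref{eq:micro1}. Taking $M=1$, we see that $h'=h-Qh$ satisfies $\|h'\|_0\les\la^{-1}\|b\|_1$. Also $\|h'\|_1\les\la\|b\|_1$, so $\|h'\|_{1/6}\les\la^{-2/3}\|b\|_1$ by interpolation. Since $MP_{>1}h=MQh+MP_{>1}h'$, estimate \eqref{eq:micro2} follows from \eqref{eq:micro1} and \eqref{eq:LP}.
\end{proof}

\section{The Construction}\label{sec:construction}

\subsection{Rescaling}

In the setting of Lemma~\ref{lem:main}, put $\si=N^{-1}$ and $\la=N^3$, and replace $\theta$ and $R$ by
\[ (Ne_R^{1/2})^{-1}\theta(\tau t,x/\Xi)\qquad\text{and}\qquad (N^2e_R)^{-1}R(\tau t,x/\Xi). \]
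These functions have period $2\pi\Xi$ and still solve \eqref{eq:SS}. Let $\ep>0$ be a small constant, to be chosen in terms of $m$, and require $C_0\ge1/\ep$. Then $\si\le\ep$, and the hypotheses give
\begin{equation}\label{eq:hyp}
[\theta]_{1/2}+[\theta]_{9/2}\le2\ep,\qquad \|R\|_{7/2}\les\si^2 .
\end{equation}
Hence $\|P_\mu\theta\|_0+\|P_\mu u\|_0\les\ep\min(\mu^{-1/2},\mu^{-9/2})$, and therefore
\begin{equation}\label{eq:grad}
\|\nab\theta\|_{7/2}+\|\nab u\|_{7/2}\les\ep .
\end{equation}
No bound on $\|\theta\|_0$ or $\|u\|_0$ will be used.

We will find $\Th=\dv W$, with frequency support in $|\zeta|\les\la$, and a stress $R_1$ for $\theta+\Th$, such that
\begin{equation}\label{eq:goal}
\|\Th\|_0\les\si,\qquad\|W\|_0\les\si^2,\qquad\|R_1\|_0+\la^{-7/2}[R_1]_{7/2}\les\si^4 .
\end{equation}
Both $\Th$ and $R_1$ will vanish on each time interval $[n,n+1]$, $n\in\Z$, on which $R$ vanishes. This implies Lemma~\ref{lem:main}. Indeed, since $\si\la^{1/2}\ge1$, Bernstein's inequality and \eqref{eq:hyp} give $[\theta+\Th]_s\les\si\la^s$ for $s\in\{\frac12,\frac92\}$. It then remains to undo the scaling and to take $C_0$ large compared with the implicit constants, which do not depend on $C_0$.

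On the intervals $[n,n+1]$ where $R$ vanishes we make no correction. The other intervals are treated independently, and we describe the construction on $[0,1]$.

\subsection{The nonlocal term in divergence form}

Given a vector field $y$, the field $v=T[\dv y]$ has mean zero and is divergence free. Hence the antisymmetric matrix
\[ \Omega^{kl}[y]=\Delta^{-1}(\pr_kv^l-\pr_lv^k) \]
satisfies $\pr_k\Omega^{kl}[y]=v^l$, and $\Omega$ is a multiplier of order zero. For any scalar $f$,
\[ v\cdot\nab f=\pr_k(\Omega^{kl}[y]\,\pr_lf)=\dv(vf). \]
We use the first identity when $y$ has the higher frequency and the second when $f$ does. Define
\[ \BB_f[y]^k=\Omega^{kl}[P_{>1}y]\,\pr_lf+\sum_{\mu\le1}\Big(\Omega^{kl}[P_\mu y]\,\pr_lP_{\le\mu}f+T^k[\dv P_\mu y]\,P_{>\mu}f\Big). \]

\begin{lem}\label{lem:B}
We have $\dv\BB_f[y]=T[\dv y]\cdot\nab f$, and
\begin{align}
\|\BB_f[y]\|_{7/2}&\les\big([f]_{1/2}+\|\nab f\|_{7/2}\big)\|y\|_{7/2},\label{eq:B1}\\
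\|\BB_f[y]\|_0&\les\big([f]_{1/2}+\|\nab f\|_0\big)\big(\|y\|_0+\|\Omega[P_{>1}y]\|_0\big).\label{eq:B2}
\end{align}
\end{lem}

\begin{proof}
The identity holds because $y-P_{>1}y-\sum_{\mu\le1}P_\mu y$ is constant. The first term of $\BB_f[y]$ is estimated directly, using \eqref{eq:LP} in the case of \eqref{eq:B1}. For $\mu\le1$ we have
\begin{gather*}
\|\Omega[P_\mu y]\|_{7/2}+\mu^{-1}\|T[\dv P_\mu y]\|_{7/2}\les\|y\|_0,\\
\|\nab P_{\le\mu}f\|_{7/2}+\mu\|P_{>\mu}f\|_0\les\mu^{1/2}[f]_{1/2},\qquad \|\nab P_{>\mu}f\|_{5/2}\les\|\nab f\|_{7/2}.
\end{gather*}
In both estimates, the summand with index $\mu$ is thus bounded by $\mu^{1/2}$ times the right hand side.
\end{proof}

\subsection{Choosing the amplitudes}

Let $X_t$ be the flow of $u$ with $X_0=\mathrm{id}$, and let $\Phi(t,\cdot)=X_t^{-1}$. By \eqref{eq:grad} and Gr\"onwall's inequality,
\[ \|\nab X_t-\mathrm{Id}\|_{7/2}+\|\nab\Phi-\mathrm{Id}\|_{7/2}\les\ep\qquad\text{for }0\le t\le1 .\]
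In particular, composition with $X_t$ or $\Phi$ is bounded on $C^{7/2}$. For small $\ep$, the vector fields $A_j=A(\nab(\xi^{(j)}\cdot\Phi))$ are well defined and satisfy
\begin{equation}\label{eq:Aj}
\|A_j-\hat A_j\|_{7/2}\les\ep .
\end{equation}
Fix real functions $g_1,\dots,g_d\in C_c^\infty((0,1))$ with disjoint supports and $\int g_j^2dt=1$.

\begin{prop}[Exact Control]\label{prop:control}
If $\ep$ is small enough, there are a continuous vector field $y(t,x)$ and functions $\gamma_j(x)$, all periodic in $x$, with
\[ y(0,\cdot)=y(1,\cdot)=0,\qquad\gamma_j\ge\si^2,\qquad\|y\|_{7/2}+\|\gamma_j\|_{7/2}\les\si^2, \]
such that $\psi=\dv y$ solves
\begin{equation}\label{eq:lin}
\pr_t\psi+u\cdot\nab\psi+T[\psi]\cdot\nab\theta+\dv\Big(R+\sum_jg_j^2\,\gamma_j(\Phi)A_j\Big)=0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal X$ be the Banach space of continuous, spatially periodic vector fields on $[0,1]\times\R^d$ with $\|F\|_{7/2}<\infty$. By interpolation, its elements are continuous in time with values in $C^s$ for $s<7/2$, so the operators below preserve $\mathcal X$. Given $F\in\mathcal X$, define functions $c_j(x)$ and a field $y\in\mathcal X$ by
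\begin{align*}
\sum_jc_j(x)\hat A_j&=\int_0^1F(t,X_t(x))\,dt,\\
y(t,X_t(x))&=\int_0^t\Big(F(t',X_{t'}(x))-\sum_jg_j^2(t')c_j(x)\hat A_j\Big)dt'.
\end{align*}
They depend linearly on $F$ and satisfy
\begin{equation}\label{eq:model}
(\pr_t+u\cdot\nab)y+\sum_jg_j^2c_j(\Phi)\hat A_j=F,\qquad y(0,\cdot)=y(1,\cdot)=0 .
\end{equation}
Moreover $\|y\|_{7/2}+\max_j\|c_j\|_{7/2}\le C_1\|F\|_{7/2}$, with $C_1=C_1(m)$.

For a constant $K\ge1$, consider the equation
\begin{equation}\label{eq:fixed}
F=-R+y\cdot\nab u-\BB_\theta[y]-\sum_jg_j^2\big(K\si^2+c_j(\Phi)\big)(A_j-\hat A_j).
\end{equation}
Its right side is an affine function of $F$. By \eqref{eq:hyp}, \eqref{eq:grad}, \eqref{eq:B1} and \eqref{eq:Aj}, the linear part has norm $O(\ep)$ on $\mathcal X$, and the constant part has norm at most $C_2(1+K\ep)\si^2$, with $C_2=C_2(m)$. Set $K=4C_1C_2+1$. Take $\ep$ so small that $K\ep\le1$ and the linear part has norm at most $1/2$. Then \eqref{eq:fixed} has a solution with $\|F\|_{7/2}\le4C_2\si^2$. Consequently $|c_j|\le(K-1)\si^2$, and $\gamma_j=K\si^2+c_j$ has the required bounds.

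Combining \eqref{eq:model} and \eqref{eq:fixed} gives
\[ \pr_ty+u\cdot\nab y-y\cdot\nab u+\BB_\theta[y]+R+\sum_jg_j^2\gamma_j(\Phi)A_j=K\si^2\sum_jg_j^2\hat A_j .\]
The right side does not depend on $x$. Since $\dv u=0$, we have $\dv(u\cdot\nab y-y\cdot\nab u)=u\cdot\nab\psi$. Taking the divergence and using Lemma~\ref{lem:B} proves \eqref{eq:lin}.
\end{proof}

By \eqref{eq:LP}, the correction $\psi$ satisfies
\begin{equation}\label{eq:psi}
\|\psi\|_{5/2}+\|T[\psi]\|_{5/2}\les\si^2 .
\end{equation}

\subsection{The waves}

Let $\tilde u=u+T[\psi]$, and let $\tilde\Phi$ be the inverse of its flow, with $\tilde\Phi(0,x)=x$. This map preserves volume, and $\|\nab\tilde\Phi-\mathrm{Id}\|_1\les\ep$. The difference $\tilde\Phi-\Phi$ vanishes at $t=0$ and solves $(\pr_t+\tilde u\cdot\nab)(\tilde\Phi-\Phi)=-T[\psi]\cdot\nab\Phi$. By \eqref{eq:psi},
\begin{equation}\label{eq:flows}
\|\tilde\Phi-\Phi\|_1\les\si^2 .
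\end{equation}
We now fix $\ep$, small enough that the phases $\xi^{(j)}\cdot\tilde\Phi$ satisfy the hypotheses of Lemma~\ref{lem:micro}. Define
\begin{gather*}
Y_j(x)=\frac{2\gamma_j^{1/2}(x)\,\xi^{(j)}}{\la|\xi^{(j)}|^2}\sin(\la\xi^{(j)}\cdot x),\qquad Z_j=(\nab\tilde\Phi)^{-1}Y_j(\tilde\Phi),\\
Z=\sum_jg_j(t)Z_j,\qquad w=\dv Z .
\end{gather*}
These functions have period $2\pi\Xi$, because $\la$ and $\Xi$ are integers. Since $\det\nab\tilde\Phi=1$, the Piola identity gives $\dv Z_j=(\dv Y_j)(\tilde\Phi)$. Therefore
\begin{equation}\label{eq:transport}
(\pr_t+\tilde u\cdot\nab)w=\dv\sum_jg_j'Z_j,\qquad \|Z_j\|_0\les\si/\la=\si^4 .
\end{equation}

At a given time, at most one $g_j$ is nonzero. For that $j$, write $\xi=\xi^{(j)}\cdot\tilde\Phi$ and $a=g_j\gamma_j^{1/2}(\tilde\Phi)$. Proposition~\ref{prop:control} gives $\|\gamma_j^{1/2}\|_2\les\si$. Hence
\begin{equation}\label{eq:shape}
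w=2a\cos(\la\xi)+\la^{-1}a_1\sin(\la\xi),\qquad Z=\la^{-1}a_2\sin(\la\xi),
\end{equation}
with $\|a\|_1+\|a_1\|_1+\|a_2\|_1\les\si$. We apply Lemma~\ref{lem:micro} with the phases $\pm\xi$, noting that $\la^{-2/3}=\si^2$. In the decomposition $T[w]=T[P_{>1}w]+T[\dv P_{\le1}Z]$, the last term is $O(\si^4)$ by \eqref{eq:LP}. We obtain
\begin{gather}
T[w]=2\re\big(a\,m(\nab\xi)e^{i\la\xi}\big)+O(\si^3),\label{eq:Tw}\\
\|w-Qw\|_0+\|T[w]-T[Qw]\|_0\les\si^3,\label{eq:loc}\\
\|Z\|_0+\|\Omega[P_{>1}Z]\|_0\les\si^4 .\label{eq:Z}
\end{gather}

\section{Estimates for the New Stress}\label{sec:stress}

\subsection{The uniform bounds}

From \eqref{eq:shape} and \eqref{eq:Tw},
\[ wT[w]=a^2A(\nab\xi)+2\re\big(ve^{2i\la\xi}\big)+O(\si^4),\qquad v=a^2m(\nab\xi). \]
By \eqref{eq:flows}, the first term equals $g_j^2\gamma_j(\Phi)A_j+O(\si^4)$. For the second term we use $v\cdot\nab\xi=0$, which is the cancellation found in \cite{IV}. The antisymmetric matrix
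\[ S^{kl}=\frac{e^{2i\la\xi}}{2i\la|\nab\xi|^2}\big(v^l\pr_k\xi-v^k\pr_l\xi\big) \]
satisfies $\pr_kS^{kl}=v^le^{2i\la\xi}+O(\si^2/\la)$, and $\pr_l\pr_kS^{kl}=0$ in the sense of distributions. It follows that
\begin{equation}\label{eq:self}
\dv(wT[w])=\dv\Big(\sum_jg_j^2\gamma_j(\Phi)A_j+R_S\Big),\qquad\|R_S\|_0\les\si^4,
\end{equation}
where $R_S$ is continuous and vanishes when all the $g_j$ do.

Put $\Th^\circ=\psi+w$ and $U^\circ=T[\Th^\circ]$. Inserting \eqref{eq:lin}, \eqref{eq:transport}, \eqref{eq:self} and Lemma~\ref{lem:B} into \eqref{eq:expand}, we find that $\theta+\Th^\circ$ solves \eqref{eq:SS} with the stress
\[ R^\circ=\psi T[\psi]+\sum_jg_j'Z_j+\BB_{\theta+\psi}[Z]+R_S .\]
These four terms are bounded by \eqref{eq:psi}, by \eqref{eq:transport}, by \eqref{eq:B2} and \eqref{eq:Z}, and by \eqref{eq:self}, respectively. Thus
\begin{equation}\label{eq:Rcirc}
\|R^\circ\|_0\les\si^4,\qquad\|\Th^\circ\|_0+\|U^\circ\|_0\les\si .
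\end{equation}
Both $\Th^\circ$ and $R^\circ$ vanish at $t=0$ and $t=1$. The constructions on the intervals $[n,n+1]$ therefore join into a scalar-stress field defined for all time.

\subsection{The derivative bounds}

We recover derivatives by a frequency cutoff. Let $P=P_{\le4\Lambda\la}$ and set
\[ \Th=P\Th^\circ,\qquad U=PU^\circ,\qquad W=P(y+Z). \]
The first two bounds in \eqref{eq:goal} are clear. Applying $P$ to the equation
\[ \pr_t\Th^\circ+\dv(u\Th^\circ+\theta U^\circ+\Th^\circ U^\circ)=\dv(R^\circ-R) \]
shows that $\theta+\Th$ solves \eqref{eq:SS} with the stress
\[ R_1=PR^\circ+(1-P)R+\big(u\Th-P(u\Th^\circ)\big)+\big(\theta U-P(\theta U^\circ)\big)+\big(\Th U-P(\Th^\circ U^\circ)\big). \]
It vanishes on every interval $[n,n+1]$ on which $R$ does.

The first two terms are $O(\si^4)$ by \eqref{eq:Rcirc} and \eqref{eq:hyp}. The next two are commutators, and $\|fPh-P(fh)\|_0\les\la^{-1}\|\nab f\|_0\|h\|_0$ bounds them by $\si/\la=\si^4$. For the last term, let $\Th^\flat=P_{\le\la}\psi+Qw$ and $U^\flat=T[\Th^\flat]$. These have frequencies at most $2\Lambda\la$, so $P$ fixes $\Th^\flat$, $U^\flat$ and $\Th^\flat U^\flat$. By \eqref{eq:psi} and \eqref{eq:loc}, they differ from $\Th^\circ$ and $U^\circ$ by $O(\si^3)$. Hence both $\Th U$ and $P(\Th^\circ U^\circ)$ equal $\Th^\flat U^\flat+O(\si^4)$. This proves $\|R_1\|_0\les\si^4$.

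Finally, let $\|f\|_*=\|f\|_0+\la^{-7/2}[f]_{7/2}$, so that $\|fh\|_*\les\|f\|_*\|h\|_*$. Put
\[ R'=(1-P)R+\Th\,(1-P)u+U\,(1-P)\theta .\]
By \eqref{eq:hyp} and \eqref{eq:grad}, the functions $(1-P)R$, $(1-P)u$ and $(1-P)\theta$ are $O(\la^{-7/2})$ in this norm. Also $\|\Th\|_*+\|U\|_*\les\si$. Thus $\|R'\|_*\les\si^4$. The difference $R_1-R'$ has frequencies at most $16\Lambda\la$, so
\[ \|R_1-R'\|_*\les\|R_1-R'\|_0\les\si^4 .\]
This establishes \eqref{eq:goal} and completes the proof of Lemma~\ref{lem:main}.\qed

\section{Proof of the Existence Results}\label{sec:iterate}

\subsection{Proof of Theorem~\ref{thm:h}}

Let $\theta_{(0)}=f$ and $R_{(0)}=\nab\Delta^{-1}(\pr_tf+\dv(fT[f]))$. This is a smooth scalar-stress field, and the time support of $R_{(0)}$ is a compact subset of $J$. For some $e_0\ge1$ depending only on $f$, it has levels below $(n,e_0,e_0)$ for every integer $n\ge1$. Fix $n$ and define
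\[ N_k=C_0^{k+1},\qquad\Xi_k=n\,C_0^{3k(k+1)/2},\qquad e_k=C_0^{-k^2}e_0 .\]
Then $\Xi_{k+1}=N_k^3\Xi_k$ and $e_{k+1}=C_0N_k^{-2}e_k$. We apply Lemma~\ref{lem:main} repeatedly, with $N=N_k$ at stage $k$. It produces fields $(\theta_{(k+1)},R_{(k+1)})$ with levels below $(\Xi_{k+1},C_0e_k,e_{k+1})$. The condition on $N$ holds at every stage, because $N_0=C_0$ and
\[ C_0(C_0e_k/e_{k+1})^{1/2}=C_0N_k=N_{k+1}. \]

By \eqref{eq:corr}, the corrections $\Th_{(k)}=\dv W_{(k)}$ satisfy
\[ \sum_k\|\Th_{(k)}\|_0\le C(f,m),\qquad\sum_k\|W_{(k)}\|_0\le C(f,m)/n .\]
So $\theta_{(k)}$ converges uniformly to a limit $\theta_n$, and $T[\theta_{(k)}]$ converges in $L^\infty_tL^2_x$. As $R_{(k)}\to0$ uniformly, $\theta_n$ solves \eqref{eq:AS}. The same two bounds show that $\theta_n\rightharpoonup f$ weak-$*$. All corrections are supported within distance
\[ \sum_k(N_k\Xi_ke_k^{1/2})^{-1}\le\frac1n\sum_kC_0^{-k-1}\le\frac1n \]
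of the time support of $R_{(0)}$. After discarding finitely many $n$, we have $\theta_n=f$ for $t\notin J$.

It remains to estimate the modulus of continuity. Constants may now depend on $n$ and $f$. Since $e_k^{1/2}\approx C_0^{3k/2}\Xi_{k+1}^{-1/3}$, estimate \eqref{eq:corr} gives
\[ \|\Th_{(k)}\|_0+\Xi_{k+1}^{-1}\|\nab\Th_{(k)}\|_0\les C_0^{3k/2}\Xi_{k+1}^{-1/3}. \]
For $0<r\le1/n$, choose $j\ge0$ with $\Xi_{j+1}^{-1}<r\le\Xi_j^{-1}$. Using the gradient bound for $k<j$ and the uniform bound for $k\ge j$, we get
\[ \omega_{\theta_n}(r)\les r+C_0^{3j/2}\big(r\,\Xi_j^{2/3}+\Xi_{j+1}^{-1/3}\big)\les C_0^{3j/2}r^{1/3}. \]
Now $\log(1/r)\ge\log\Xi_j\ge\frac32j^2\log C_0$. Hence $\omega_{\theta_n}\les\omega_B$ with $B=(\frac32\log C_0)^{1/2}$.

Since $\sum_{\mu\ge1}\min(1,\mu r)\,\omega_B(1/\mu)\les\omega_B(r)$, estimate \eqref{eq:mod} gives $\omega_{u_n}\les\omega_B$. The equation then yields
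\[ \|\pr_tP_\mu\theta_n\|_0+\|\pr_tP_\mu u_n\|_0\les\mu\|P_\mu(\theta_nu_n)\|_0\les\mu\,\omega_B(1/\mu). \]
The spatial means of $\theta_n$ and $u_n$ are constant, so the same sum bounds their increments in time.\qed

\subsection{Proof of Corollary~\ref{cor:glue}}

Let $\bar\theta$ be the mean of $\theta_{(0)}$. Take a smooth cutoff $\eta(t)$ that equals $1$ for $|t|\le5t_0/8$ and vanishes for $|t|\ge3t_0/4$. Apply Theorem~\ref{thm:h} with $f=\bar\theta+\eta\,(\theta_{(0)}-\bar\theta)$ and $J=\{t_0/2<|t|<4t_0/5\}$.\qed

\subsection{Existence in Theorem~\ref{thm:main}}

If $d=2$, then $m$ is nondegenerate. Apply Theorem~\ref{thm:h} to a nonzero $f\in C_c^\infty(I\times\T^2)$ with zero spatial mean, taking for $J$ a neighborhood of its time support that is compactly contained in $I$. For large $n$ the solution $\theta_n$ is nonzero, and it lies in $C^\alpha_{t,x}$ for every $\alpha<1/3$, as does $u_n$.

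If $d>2$, choose $\xi,\xi'\in\Z^d$ with $\xi'\cdot A(\xi)\ne0$. These vectors are linearly independent, since $\xi\cdot A(\xi)=0$. Let $Gx=(\xi\cdot x,\xi'\cdot x)$. The symbol $\tilde m(k)=G\,m(G^\top k)$ on $\R^2$ satisfies our standing assumptions. It is not odd, because $\tilde m(1,0)+\tilde m(-1,0)=GA(\xi)\ne0$. Let $\vartheta$ be the solution just constructed for the operator $\tilde T$ with symbol $\tilde m$, and put $\theta(t,x)=\vartheta(t,Gx)$. Comparing Fourier series gives $G\,T[\theta]=\tilde T[\vartheta]\circ G$. As $\theta T[\theta]$ depends on $x$ only through $Gx$, it follows that $\theta$ solves \eqref{eq:AS}. It is nonzero and has modulus $C\omega_B$. So does $T[\theta]$, by the last paragraph of the proof of Theorem~\ref{thm:h}.\qed

\section{Proof of Energy Conservation at the Endpoint}\label{sec:rigid}

We first prove Theorem~\ref{thm:passive}. In this section norms are taken at a fixed time. Fix a test function $\phi\in C_c^\infty(I\times\T^d)$. Implicit constants may depend on $d$, $\alpha$ and $\phi$, while the constants $C$ depend only on $d$ and $\alpha$.

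\subsection{The flux}

Let $\theta_\ell$ and $u_\ell$ denote standard spatial mollifications at scale $\ell$, and put
\[ R=u_\ell\theta_\ell-(u\theta)_\ell,\qquad\Pi_\ell=R\cdot\nab\theta_\ell .\]
Let $a(t),b(t)\ge1$ be upper bounds for $[\theta(t)]_{\alpha,\ell}$ and $[u(t)]_{\beta,\ell}$, with $a^2b\in L^1(I)$. Since $\alpha+\beta=1-\alpha$, the usual mollifier and commutator estimates \cite{CET} read
\begin{equation}\label{eq:CET}
[\theta_\ell]_\alpha\le Ca,\qquad[u_\ell]_\beta\le Cb,\qquad\|R\|_0\le Cab\,\ell^{1-\alpha},\qquad\|\Pi_\ell\|_0\le Ca^2b .
\end{equation}
We have $\pr_t\theta_\ell+u_\ell\cdot\nab\theta_\ell=\dv R$, and $\theta_\ell$ is smooth in $x$ and absolutely continuous in $t$. So for every smooth $F$,
\begin{equation}\label{eq:chain}
\pr_tF(\theta_\ell)+\dv\big(F(\theta_\ell)u_\ell-F'(\theta_\ell)R\big)=-F''(\theta_\ell)\,\Pi_\ell .
\end{equation}
For $F(s)=s^2$, under either hypothesis of Theorem~\ref{thm:passive}, the left side converges in distributions to $\pr_t\theta^2+\dv(\theta^2u)$ as $\ell\to0$. It therefore suffices to prove that
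\begin{equation}\label{eq:todo}
\int_I\int_{\T^d}\Pi_\ell\,\phi\,dxdt\to0\qquad\text{for }\ell=2^{-3n},\ n\to\infty .
\end{equation}

\subsection{The exponential weights}

Let $\rho(z)=c_de^{-\sqrt{1+|z|^2}}$ have integral $1$ on $\R^d$, and let $\rho_r(z)=r^{-d}\rho(z/r)$. Then $|\nab\rho_r|\le\rho_r/r$. Fix a number $\kappa>0$ that does not depend on time. For $0<r\le1$ define
\[ k=\kappa r^{-\alpha},\qquad E=e^{k\theta_\ell},\qquad H=\rho_r*E,\qquad\Gamma_r(x,y)=\frac{\rho_r(x-y)E(y)}{H(x)} .\]
For each $(t,x)$, the function $\Gamma_r(x,\cdot)$ is a probability density on $\R^d$. Its width is governed by
\[ L=L(t)=1+(\kappa a(t))^{1/(1-\alpha)}, \]
which does not depend on $r$.

\begin{lem}\label{lem:weights}
For $0<\gamma\le1$ and $|y-y'|\le r$,
\begin{gather}
\Gamma_r(x,y)\le e^{CL}r^{-d}e^{-|x-y|/(2r)},\label{eq:G1}\\
\int_{\R^d}\Gamma_r(x,y)|x-y|^\gamma dy\le C(Lr)^\gamma,\label{eq:G2}\\
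|\Gamma_r(x,y')-\Gamma_r(x,y)|\le e^{CL}\big(|y-y'|/r\big)^\alpha\,\Gamma_r(x,y).\label{eq:G3}
\end{gather}
\end{lem}

\begin{proof}
Write $z=(x-y)/r$. By \eqref{eq:CET} and Young's inequality,
\[ k|\theta_\ell(x)-\theta_\ell(y)|\le C\kappa a|z|^\alpha\le\tfrac12|z|+CL .\]
Hence $H(x)\ge e^{-CL}E(x)$ and $E(y)\le e^{|z|/2+CL}E(x)$, which gives \eqref{eq:G1}. By Jensen's inequality and \eqref{eq:G1},
\[ \exp\Big(\frac14\int\Gamma_r|z|\,dy\Big)\le\int\Gamma_re^{|z|/4}dy\le e^{CL}. \]
This proves \eqref{eq:G2} for $\gamma=1$, and the general case follows from H\"older's inequality. Finally, since $\kappa a\le L$,
\[ |\log\Gamma_r(x,y')-\log\Gamma_r(x,y)|\le\frac{|y-y'|}r+C\kappa a\Big(\frac{|y-y'|}r\Big)^\alpha\le CL\Big(\frac{|y-y'|}r\Big)^\alpha, \]
which implies \eqref{eq:G3}.
\end{proof}

Define the reweighted test function
\[ \phi_r(t,y)=\int_{\R^d}\phi(t,x)\,\Gamma_r(x,y)\,dx .\]
The kernel $\Gamma_r$ is invariant under simultaneous translation of $x$ and $y$ by a period. So $\phi_r$ is periodic, and for every bounded periodic $h$,
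\begin{equation}\label{eq:dual}
\int_{\T^d}\phi_r\,h\,dy=\int_{\T^d}\phi(x)\int_{\R^d}\Gamma_r(x,y)h(y)\,dy\,dx .
\end{equation}

\begin{lem}[The Weighted Flux Is Small]\label{lem:flux}
We have
\[ \Big|\int_I\int_{\T^d}\Pi_\ell\,\phi_r\Big|\les\int_I\Big(\frac{bL^\beta}{\kappa^2}+\frac{ab}\kappa\Big(\frac\ell r\Big)^{1-\alpha}+\frac{r^\alpha}\kappa\|\theta\|_0(1+\|u\|_0)\Big)dt .\]
\end{lem}

\begin{proof}
Take $F(s)=e^{ks}$ in \eqref{eq:chain} and convolve with $\rho_r$. This gives
\[ (\pr_t+u_\ell\cdot\nab)H(x)+k^2\rho_r*(E\,\Pi_\ell)(x)=\int_{\R^d}\nab\rho_r(x-y)\cdot\big(u_\ell(x)-u_\ell(y)+kR(y)\big)E(y)\,dy .\]
Divide by $k^2H(x)$, and use $|\nab\rho_r|\le\rho_r/r$, \eqref{eq:CET} and \eqref{eq:G2}. We obtain
\begin{align*}
\Big|\frac{(\pr_t+u_\ell\cdot\nab)\log H}{k^2}+\int_{\R^d}\Gamma_r(x,y)\Pi_\ell(y)\,dy\Big|
&\les\frac{b(Lr)^\beta+kab\,\ell^{1-\alpha}}{k^2r}\\
&=\frac{bL^\beta}{\kappa^2}+\frac{ab}\kappa\Big(\frac\ell r\Big)^{1-\alpha},
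\end{align*}
where the last step uses $2\alpha+\beta=1$. Multiply by $\phi$, integrate over $I\times\T^d$, and apply \eqref{eq:dual}. In the term containing $\log H$, move the derivatives onto $\phi$, using $\dv u_\ell=0$. Since $|\log H|\le k\|\theta\|_0$, this term is bounded by a constant times $k^{-1}\int_I\|\theta\|_0(1+\|u\|_0)\,dt$.
\end{proof}

\begin{lem}[Averaging over Scales]\label{lem:avg}
Let $\bar\phi=\frac1n\sum_{j=n+1}^{2n}\phi_{2^{-j}}$. For almost every time,
\[ \|\bar\phi-\phi\|_{L^1(\T^d)}\les\min\big(1,\ e^{CL}n^{-1/2}\big). \]
\end{lem}

\begin{proof}
Formula \eqref{eq:dual} gives $\|\phi_r\|_{L^1}\le\|\phi\|_{L^1}$, which proves the first bound. Together with \eqref{eq:G2}, it also gives
\[ \Big|\int_{\T^d}(\phi_r-\phi)h\Big|=\Big|\int_{\T^d}\phi(x)\int_{\R^d}\Gamma_r(x,y)\big(h(y)-h(x)\big)dy\,dx\Big|\les(Lr)^\alpha[h]_\alpha .\]
By \eqref{eq:G1} and \eqref{eq:G3}, $\|\phi_r\|_0+r^\alpha[\phi_r]_\alpha\les e^{CL}$. Therefore, for $r'\le r\le1$,
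\[ \Big|\int_{\T^d}(\phi_{r'}-\phi)(\phi_r-\phi)\Big|\les(Lr')^\alpha[\phi_r-\phi]_\alpha\les e^{CL}(r'/r)^\alpha .\]
Summing over all pairs of scales gives $\|\bar\phi-\phi\|_{L^2}^2\les e^{CL}/n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:passive}}

Take $\ell=2^{-3n}$ and write $\phi=\bar\phi+(\phi-\bar\phi)$. For the scales $r$ that occur in $\bar\phi$, both $r^\alpha$ and $(\ell/r)^{1-\alpha}$ are at most $2^{-\alpha n}$. Lemmas~\ref{lem:flux} and \ref{lem:avg} and the bound on $\Pi_\ell$ in \eqref{eq:CET} give, for every $\kappa>0$,
\begin{equation}\label{eq:key}
\begin{split}
\Big|\int_I\int_{\T^d}\Pi_\ell\,\phi\Big|\les{}&\int_I\frac{bL^\beta}{\kappa^2}\,dt+\int_Ia^2b\,\min\big(1,e^{CL}n^{-1/2}\big)\,dt\\
&+\frac{2^{-\alpha n}}\kappa\int_I\big(ab+\|\theta\|_0(1+\|u\|_0)\big)\,dt .
\end{split}
\end{equation}

In case (a), take $a=1+\|\theta(t)\|_\alpha$ and $b=1+\|u(t)\|_\beta$. These do not depend on $n$, and $a^2b\in L^1(I)$. Fix $\kappa\ge1$ and let $n\to\infty$. The last two terms of \eqref{eq:key} tend to zero by dominated convergence. Since $\beta\le1-\alpha$, we have $L^\beta\le2\kappa a$, so the first term is at most $2\kappa^{-1}\int_Iab\,dt$. Letting $\kappa\to\infty$ proves \eqref{eq:todo}.

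In case (b), take the constants $a=1+\sup_t[\theta]_{\alpha,\ell}$ and $b=1+\sup_t[u]_{\beta,\ell}$. By hypothesis $a^2b=o(\log n)$. With $C$ the constant in \eqref{eq:key}, choose
\[ \kappa=\frac1a\Big(\frac{\log n}{4C}\Big)^{1-\alpha},\qquad\text{so that}\qquad L=1+\frac{\log n}{4C}. \]
The first term of \eqref{eq:key} is then bounded by a constant times
\[ a^2b\,(\log n)^{\beta-2+2\alpha}=\frac{a^2b}{\log n}=o(1). \]
The second term is $O(a^2b\,n^{-1/4})$, and the third is $O(2^{-\alpha n}a^2b)$. This proves \eqref{eq:todo}.\qed

\subsection{Proof of Theorem~\ref{thm:end} and completion of Theorem~\ref{thm:main}}

We apply Theorem~\ref{thm:passive} with $\alpha=\beta=1/3$. In case (a), $T$ is bounded on $C^{1/3}(\T^d)$, so we may take $p=q=3$. In case (b), estimate \eqref{eq:mod} shows that $u$ is bounded and that $\omega_u(r)=o((r\log\log(1/r))^{1/3})$. For $f=\theta$ and $f=u$ we then have
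\[ \sup_t\,[f]_{1/3,\ell}\le\sup_{r\ge\ell}r^{-1/3}\omega_f(r)=o\big((\log\log(1/\ell))^{1/3}\big), \]
as required. This proves Theorem~\ref{thm:end}.

Finally, let $\theta\in C^\alpha_{t,x}$, $\alpha\ge1/3$, be a solution with compact support in time. By Theorem~\ref{thm:end}(a) its energy is constant, so $\theta=0$. Together with Section~\ref{sec:iterate}, this proves Theorem~\ref{thm:main}.\qed

\section{Concluding Discussion}\label{sec:concl}

For smooth symbols that are not odd, Theorem~\ref{thm:main} settles the question of energy conservation on the H\"older scale. In particular, it answers the third question at the end of \cite{IV}. The following problems are not resolved here.
\begin{enumerate}
\item \emph{The exact modulus.} Energy is conserved for moduli $o((r\log\log(1/r))^{1/3})$, and conservation can fail for $r^{1/3}\exp(B\sqrt{\log(1/r)})$. We do not know where the transition lies between them. The martingale heuristic points to the first modulus, but reaching it would require a scheme that does not lose a constant factor at each stage.
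\item \emph{Other symbols.} For odd symbols such as that of SQG we prove only the conservation statement. Our construction also uses the smoothness of $m$ on the whole sphere, so unlike that of \cite{IV} it does not cover the magneto-geostrophic equation.
\item \emph{The Euler equations.} The proof of Theorem~\ref{thm:end} rests on \eqref{eq:chain} for exponential $F$. The pressure destroys this identity for the velocity field, and we make no claim about the endpoint of Onsager's original conjecture.
\end{enumerate}

\end{document}
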